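\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\CL}{\mathcal L}
\newcommand{\CF}{\mathcal F}
\newcommand{\CT}{\mathcal T}
\newcommand{\fh}{\mathfrak h}
\newcommand{\Max}{\mathrm{Max}}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}

\title{The directed landscape has profiles with five maximizers, but none with six}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In 2021, Corwin, Hammond, Hegde and Matetski asked how many maximizers a profile $x\mapsto\CL(y,s;x,t)$ of the directed landscape can have when its source $(y,s)$ and its time $t$ are all free to vary. They conjectured that the triples $(y,s,t)$ with $k$ maximizers form a set of dimension $3-k/3$, so that eight or nine maximizers would occur. We answer the question for every $k$. The conjectured formula holds for $k=2,3$. For $k=4$ and $k=5$ the dimensions are $4/3$ and $1/3$, and almost surely no profile has six maximizers.

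These facts follow from a classification. Let $k$ be the number of maximizers of a profile, and $j$ the largest number of disjoint geodesics from its source to them. Exactly nine pairs $(j,k)$ occur, namely those with $1\le j\le3$ and $j\le k\le j+2$, and each occurs on a set of dimension $3-k/3-j(j-1)/6$.

The proof separates the influence of the source from that of the terminal time. It uses the coalescence of geodesics, the Brownian absolute continuity theorem of Sarkar and Vir\'ag, and Dauvergne's theorems on star points and on non-uniqueness times.
\end{abstract}

\maketitle

\section{Introduction and main result}

The directed landscape $\CL$ of Dauvergne, Ortmann and Vir\'ag \cite{DOV} couples the KPZ fixed points \cite{MQR} started from all initial data at all times. In particular it contains the three-parameter family of narrow wedge profiles $x\mapsto\CL(y,s;x,t)$. Any one of these almost surely has a unique maximizer. This was conjectured by Johansson \cite{Joh} and proved in \cite{CH,MFQR,Pim}.

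Corwin, Hammond, Hegde and Matetski \cite{CHHM} began the study of the parameters at which uniqueness fails. They showed that for a fixed source the exceptional times have dimension at most $2/3$, and they made three conjectures. Two concern a fixed source, and Dauvergne proved them in \cite{Dau24}: the times with two and with three maximizers are dense and have dimensions $2/3$ and $1/3$. The third concerns the whole family of profiles. We settle it here, and find that its formula is wrong from four maximizers onward.

\subsection{Polymers and their types}

Let $X=\{(y,s,t)\in\R^3:s<t\}$. We write its elements as $(p,t)$, where $p=(y,s)$ is the \emph{source}. Put $\Max(p,t)=\max_x\CL(p;x,t)$. A \emph{maximizer} of $(p,t)$ is a point $x$ at which this maximum is attained. A \emph{polymer} of $(p,t)$ is a geodesic from $p$ to $(x,t)$, where $x$ is a maximizer. Define
\begin{align*}
k(p,t)&=\text{the number of maximizers of }(p,t),\\
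j(p,t)&=\text{the largest number of polymers of $(p,t)$ that pairwise meet only at }p.
\end{align*}
The pair $(j,k)$ is the \emph{type} of $(p,t)$, and $X_{j,k}$ is the set of triples of that type.

As in \cite{CHHM}, Hausdorff dimension in $X$ is computed with the distance
\begin{equation}\label{e.dist}
|y-y'|^{3/2}+|s-s'|+|t-t'|,
\end{equation}
whose cube root is a metric. A time axis then has dimension $1$, the plane of sources has dimension $5/3$, and $X$ has dimension $8/3$.

\subsection{The main results on Hausdorff dimension}

\begin{thm}\label{t.main}
Almost surely, the types that occur in $X$ are exactly those with $1\le j\le 3$ and $j\le k\le j+2$, and for each of them
\[
\dim X_{j,k}=3-\frac k3-\frac{j(j-1)}6 .
\]
In particular, some profiles have five maximizers and no profile has more.
\end{thm}

The nine dimensions are as follows. A dash marks an empty set.
\[
\begin{array}{c|cccccc}
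 &k=1&k=2&k=3&k=4&k=5&k\ge6\\ \hline
j=1&8/3&7/3&2&-&-&-\\
j=2&-&2&5/3&4/3&-&-\\
j=3&-&-&1&2/3&1/3&-
\end{array}
\]

Let $E_k$ be the set of $(y,s,t)$ with $t-s\ge1$ that have $k$ maximizers at pairwise distance at least one. Conjecture~1.10 of \cite{CHHM} states that $\dim E_k=\max\{3-k/3,0\}$ and that $E_{10}$ is empty.

\begin{thm}\label{t.Ek}
Almost surely,
\[
\dim E_2=\tfrac73,\qquad \dim E_3=2,\qquad \dim E_4=\tfrac43,\qquad \dim E_5=\tfrac13,\qquad E_6=\varnothing .
\]
\end{thm}

We also find the terminal times at which the largest multiplicities appear. They obey the dimension formulas for a fixed source, with two maximizers added.

\begin{thm}\label{t.times}
Almost surely, the set of times $t$ for which some source has at least four maximizers has dimension $2/3$. For five maximizers the dimension is $1/3$.
\end{thm}

\subsection{Heuristics and structure}

To have $k$ maximizers, a profile must close $k-1$ gaps between competing peaks. The landscape is H\"older-$\frac13^-$ for the distance \eqref{e.dist}, so each gap should cost $1/3$ of a dimension. This gives $8/3-(k-1)/3$, the prediction of \cite{CHHM}. That count lets every parameter act on every gap. But if two polymers share an initial segment, a small move of the source typically changes their weights by the same amount. Three facts govern the true count.

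\begin{enumerate}[label=(\roman*)]
\item A source with $j$ disjoint polymers can act on only $j-1$ of the gaps. Such a source is a geodesic $j$-star. By \cite{Dau25}, these have codimension $j(j-1)/6$ and exist only for $j\le3$.
\item The other $k-j$ gaps must be closed by the terminal time alone. Three gaps would use up its whole dimension. In this borderline case there are no solutions, so $k-j\le2$.
\item The two mechanisms can operate together. The terminal time can split one peak into three, while the source moves so as to keep two further peaks level with them.
\end{enumerate}

Section~\ref{s.prelim} collects the results that we import. Section~\ref{s.critical} proves the borderline estimate behind (ii): a three-dimensional process of gaps has a range of volume zero. Section~\ref{s.upper} writes the weight of each polymer as a function of the source plus a function of the terminal time, and deduces all the upper bounds. Section~\ref{s.lower} proves (iii) by an intermediate value argument. The theorems are assembled in Section~\ref{s.proof}.

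\subsection{Questions on related exceptional sets}

Our types record endpoints and disjoint polymers. They do not record the graph formed by all the polymers, in which branches may merge, and we do not classify these graphs. One may also maximize $\CL(p;x,t)+g(x)$ for a fixed function $g$. We expect that five remains an upper bound for every $g$ of at most linear growth, but our borderline estimate uses $g=0$.

\subsection{A brief discussion of earlier work}

The closest works are Dauvergne's papers \cite{Dau24} and \cite{Dau25}. From the first we take the dimensions of the non-uniqueness times of a fixed source. We also take the ideas of passing between initial data by the absolute continuity theorem of \cite{SV}, and of describing a peak by a Bessel process. Section~\ref{s.critical} treats a borderline of the same kind as the one left undecided there for four maximizers. Its covering argument is adapted from Talagrand's method for the polarity of points in the critical dimension \cite{Tal}; see also \cite{DMX}.

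The paper \cite{Dau25} classifies the geodesic networks between two points. It supplies the dimensions of the star points, and it is our model for counting dimension by stars and ties. Related classifications for infinite geodesics appear in \cite{RAS}. The sources built in Section~\ref{s.lower} are points where two interfaces merge; such interfaces are studied in \cite{RV,Bha}.

\subsection{Notation}

Brownian motions and Bessel processes have rate two. We write $\CF_r$ for the $\sigma$-algebra generated by $\CL$ up to time $r$, and $\one=(1,\dots,1)$. The \emph{level} of a point $(y,s)$ is $s$. Constants $C$ may change from line to line.

\section{The directed landscape and the KPZ fixed point}\label{s.prelim}

The landscape is a random continuous function $\CL(z,s;x,t)$, defined for $s<t$.

\begin{prop}[\cite{DOV}, and {\cite[Proposition 2.6]{Dau24}} for (v)]\label{p.L}\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
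\item For $s<r<t$, $\CL(z,s;x,t)=\max_v\{\CL(z,s;v,r)+\CL(v,r;x,t)\}$. The restrictions of $\CL$ to non-overlapping time intervals are independent. Its law is invariant under translations, and under the scaling $q^{-1}\CL(q^2z,q^3s;q^2x,q^3t)$ for $q>0$.
\item For each $T$ there is a random $C$, with all moments finite, such that for $-T\le s<t\le T$,
\[
\Big|\CL(z,s;x,t)+\frac{(x-z)^2}{t-s}\Big|\le C(t-s)^{1/4}(1+|x|+|z|)^{1/5}.
\]
\item $\CL$ is locally H\"older-$\frac12^-$ in space and H\"older-$\frac13^-$ in time.
\item For $z\le z'$ and $x\le x'$, $\CL(z,s;x',t)+\CL(z',s;x,t)\le\CL(z,s;x,t)+\CL(z',s;x',t)$.
\item Given distinct $Y_1,\dots,Y_k\in\R$, one can couple $\CL$ with independent landscapes $\CL_1,\dots,\CL_k$ so that, for some random $\eps>0$, $\CL(Y_i+z,s;Y_i+x,t)=\CL_i(z,s;x,t)$ whenever $|z|,|x|\le\eps$ and $0\le s<t\le\eps$.
\end{enumerate}
\end{prop}

In \cite{Dau24}, (v) is stated for the intervals of radius $1/4$ about integers. The form above follows by scaling, since any finite set can be dilated to lie within $1/5$ of distinct integers.

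We often use the following consequence of (ii), which we call \emph{localization}. Suppose that $g(z)\le C+|z|$ for all $z$, and $g(x)\ge-C$. Then the maximizers of $z\mapsto g(z)+\CL(z,s;x,t)$ tend to $x$ as $t-s\to0$. This is uniform over such $g$ and over bounded $x,s,t$.

A \emph{geodesic} is a continuous path $\gamma:[s,t]\to\R$ along which $\CL$ is additive. We identify it with its graph. A point $p$ is a \emph{$j$-star} if there are $j$ geodesics starting at $p$ that pairwise meet only at $p$.

\begin{prop}\label{p.geo}
The geodesic between two given points is almost surely unique \cite{DOV}. Moreover, the following hold almost surely.
\begin{enumerate}[label=\textup{(\roman*)}]
\item \textup{(\cite{DOV}, \cite[Section 3]{DSV})} Any two points at distinct levels are joined by a leftmost geodesic. If the endpoints of a sequence of geodesics converge to two points at distinct levels, then a subsequence converges to a geodesic between those points.
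\item \textup{(\cite[Theorem 1.18]{BGH})} For each compact set of endpoint pairs there is $\eps>0$ with the following property. Two geodesics with endpoint pairs in that set, defined on the same time interval and staying within $\eps$ of each other, intersect.
\item \textup{(\cite[Theorem 1]{Bha}, \cite{Dau25})} The restriction of a geodesic on $[s,t]$ to a compact subinterval of $(s,t)$ is the only geodesic between its endpoints.
\item \textup{(\cite{Dau25})} There are no $4$-stars. For $j\le3$, the set of $j$-stars has dimension $5/3-j(j-1)/6$.
\end{enumerate}
\end{prop}

The dimensions in (iv) appear in \cite{Dau25} as $5$, $4$ and $2$, because that paper uses the cube root of our distance.

The KPZ fixed point started from $g$ at time $r$ is $\fh_t(x)=\sup_z\{g(z)+\CL(z,r;x,t)\}$. Below, $g$ is upper semicontinuous, not identically $-\infty$, and independent of the landscape after time $r$.

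\begin{prop}\label{p.fp}\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item \textup{(\cite{MQR})} If $g$ is a two-sided Brownian motion, then so is $\fh_t-\fh_t(0)$.
\item \textup{(\cite[Theorem 1.2]{SV})} If $g$ is deterministic and bounded above, and $t>r$, then on each compact interval the law of $\fh_t-\fh_t(0)$ is absolutely continuous with respect to that of Brownian motion.
\item \textup{(\cite[Theorem 1.3]{Dau24})} Let $g$ be deterministic, with $g(z)/\log^{2/3}|z|\to-\infty$ as $|z|\to\infty$, and let $m\in\{1,2,3\}$. Almost surely, the times at which $\fh_t$ has exactly $m$ maximizers meet every nondegenerate interval in $(r,\infty)$ in a set of dimension $(4-m)/3$.
\item \textup{(\cite[Theorem 2.15]{DSV})} Let $Y$ be the maximizer of a Brownian motion $B$ on a compact interval. The law of the germ at $0$ of $B(Y)-B(Y+\cdot)$ is absolutely continuous with respect to that of a two-sided Bessel-$3$ process.
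\end{enumerate}
\end{prop}

We need a countable supply of points through which all geodesics pass. Let $q,q'$ be rational points, and let $r_0$ be a rational time strictly between their levels. We call the point at level $r_0$ of the geodesic from $q$ to $q'$ the \emph{junction} with \emph{label} $(q,q',r_0)$. It is \emph{known at time $r$} if the level of $q'$ is at most $r$. In that case it is $\CF_r$-measurable. The next lemma is a standard consequence of coalescence.

\begin{lem}\label{l.junction}
Almost surely, the following hold for every geodesic $\gamma$ on any interval $[s,t]$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If geodesics $\gamma_n$ converge to $\gamma$ and $r\in(s,t)$, then $\gamma_n(r)=\gamma(r)$ for all large $n$.
\item If $s<r_0<r\le t$ and $r_0$ is rational, then $(\gamma(r_0),r_0)$ is a junction known at time $r$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Choose $\delta$ with $[r-2\delta,r+2\delta]\subset(s,t)$. By Proposition~\ref{p.geo}(ii), for large $n$ the path $\gamma_n$ meets $\gamma$ during $[r-2\delta,r-\delta]$ and again during $[r+\delta,r+2\delta]$. By Proposition~\ref{p.geo}(iii), the two agree in between.

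(b) Choose rationals with $s<r_-<r_0<r_+<r$. Take rational points at levels $r_\pm$ that converge to $(\gamma(r_\pm),r_\pm)$. By Proposition~\ref{p.geo}(i) and (iii), the geodesics between them converge to $\gamma|_{[r_-,r_+]}$. Now apply (a).
\end{proof}

\section{Maxima of the stationary KPZ fixed point}\label{s.critical}

In this section $\fh$ starts at time $0$ from a two-sided Brownian motion $B$. Fix disjoint compact intervals $K_1,\dots,K_k$ of positive length, and put $\beta_i(t)=\max_{K_i}\fh_t$. Let $\Pi:\R^k\to\R^3$ be a linear map with $\Pi\one=0$, and set $V(t)=\Pi\beta(t)$. By Proposition~\ref{p.fp}(i), the process $V$ is stationary.

\begin{prop}\label{p.null}
Almost surely, the range $V([0,\infty))$ has Lebesgue measure zero in $\R^3$.
\end{prop}

The proof rests on two lemmas about the normalized oscillation
\[
O(t,\delta)=\delta^{-1/3}\sup_{0\le u\le\delta}|V(t+u)-V(t)| .
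\]

\begin{lem}\label{l.moment}
We have $\sup_{0<\delta\le1}\E\,O(0,\delta)^4<\infty$.
\end{lem}

\begin{lem}\label{l.slow}
Almost surely, $\liminf_{n\to\infty}O(0,2^{-n})=0$.
\end{lem}

\begin{proof}[Proof of Proposition~\ref{p.null}]
By stationarity it suffices to treat $V([0,1])$. Fix $\eta>0$ and $n\ge1$. Call a grid time $t\in2^{-n}\mathbb Z\cap[0,1)$ \emph{good} if $O(t,2^{-m})\le\eta$ for some $0\le m\le n$, and \emph{bad} otherwise. Every grid time is bad with the same probability $\eps_n$, and $\eps_n\to0$ by Lemma~\ref{l.slow}.

Cover $[0,1]$ from left to right. At a good time $t$, take an interval $[t,t+2^{-m}]$ with $O(t,2^{-m})\le\eta$. At a bad time, take $[t,t+2^{-n}]$. Continue from the right endpoint, which is again a multiple of $2^{-n}$. The chosen intervals have total length at most $2$. The image of $[t,t+\delta]$ lies in a ball of volume at most $5\delta\,O(t,\delta)^3$. Hence
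\[
\mathrm{Leb}\,V([0,1])\le10\eta^3+5\cdot2^{-n}\sum_{t\text{ bad}}O(t,2^{-n})^3 .
\]
By H\"older's inequality and Lemma~\ref{l.moment}, the right side has expectation at most $10\eta^3+C\eps_n^{1/4}$. Let $n\to\infty$ and then $\eta\to0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l.moment}]
Let $Y$ be the maximizer of $B$ on $[0,\ell]$. By scaling and translation, it suffices to bound the fourth moment of
\[
\sup_{0<u\le1}\Big|\max_{[0,\ell]}\fh_u-B(Y)\Big|
\]
uniformly in $\ell>0$. The difference is at least $\CL(Y,0;Y,u)$. Since $Y$ is independent of $\CL$, Proposition~\ref{p.L}(ii) controls its negative part.

For the positive part, associate to each interval $I$ of length at most one the variable
\[
\xi_I=\sup\big\{\big(\CL(z,0;x,u)+\tfrac12(x-z)^2\big)_+:\ z\in I,\ x\in\R,\ 0<u\le1\big\}.
\]
These are independent of $B$. By Proposition~\ref{p.L}(ii) and translation invariance, their moments of each order are bounded uniformly in $I$. Starting points $z>\ell$ contribute to the difference at most
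\[
\sup_{i\ge0}\Big\{\max_{z\in[\ell+i,\ell+i+1]}\big(B(z)-B(\ell)\big)+\xi_{[\ell+i,\ell+i+1]}-\tfrac12i^2\Big\}.
\]
The law of this variable does not depend on $\ell$, and a union bound shows that it has all moments. Starting points $z<0$ are treated in the same way.

Cut $[0,\ell]$ into $N=\lceil\ell\rceil$ equal cells $I_1,\dots,I_N$, and put $G_i=B(Y)-\max_{I_i}B$. Starting points in $[0,\ell]$ contribute at most $\max_i(\xi_{I_i}-G_i)$. Consider the two Brownian motions that run outward from the ends of $I_i$. If $G_i\le\lambda$, then inside $[0,\ell]$ neither rises by more than $\lambda$ plus the oscillation of $B$ on $I_i$. The two motions and this oscillation are independent. The reflection principle therefore gives
\[
\P(G_i\le\lambda)\le\frac{C(1+\lambda)^2}{\sqrt{i(N+1-i)}}\qquad(\lambda\ge0).
\]
The sum of $(i(N+1-i))^{-1/2}$ over $i$ is bounded uniformly in $N$. Consequently
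\[
\E\max_i(\xi_{I_i}-G_i)_+^4\le\sum_{i}\E\big[\xi_{I_i}^4;\,G_i\le\xi_{I_i}\big]\le C\sup_I\E\big[\xi_I^4(1+\xi_I)^2\big]\le C.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l.slow}]
We do not need the individual maxima to move slowly. Since $\Pi\one=0$, it is enough that they move together.

\emph{Step 1: A scale-invariant model.} Take independent two-sided Bessel-$3$ processes $R_1,\dots,R_k$ and, independently, independent landscapes $\CL_1,\dots,\CL_k$. Put $W_i(0)=0$ and
\[
W_i(u)=\sup_{z,x\in\R}\{-R_i(z)+\CL_i(z,0;x,u)\}.
\]
Almost surely $R_i(z)>0$ for $z\ne0$, and $R_i(z)\ge|z|^{1/3}$ for large $|z|$. By Proposition~\ref{p.L}(ii), $W_i$ is thus finite and continuous, and the optimal pairs $(z,x)$ tend to $(0,0)$ as $u\to0$. The processes $W_i$ are independent, identically distributed and self-similar with index $1/3$.

Fix $\eta>0$, and let $A_n$ be the event that $|W_i(u)-W_1(u)|\le\eta2^{-n/3}$ for all $i$ and all $u\le2^{-n}$. By self-similarity, $\P(A_n)=\P(A_0)$. As $C[0,1]$ is separable, some ball of radius $\eta/2$ contains $W_1|_{[0,1]}$ with positive probability. With positive probability it then contains all $k$ processes. Hence $\P(\limsup A_n)\ge\P(A_0)>0$.

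For every $\eps>0$, the event $\limsup A_n$ is determined, up to a null set, by the $R_i$ on $[-\eps,\eps]$ and the $\CL_i$ on the time interval $[0,\eps]$. Write each $R_i$ as the norm of a three-dimensional Brownian motion. Form blocks, indexed by $m$, from the Brownian increments on $\pm[2^{-m-1},2^{-m}]$ and the landscapes on the time interval $[2^{-m-1},2^{-m}]$. These blocks are independent. By composition and continuity, $\limsup A_n$ is a tail event for them. So it has probability one.

\emph{Step 2: Transfer.} Let $Y_i$ be the maximizer of $B$ on $K_i$. It is almost surely unique and interior. By Proposition~\ref{p.L}(ii), the optimal pairs in
\[
\beta_i(u)=\max_{z\in\R,\,x\in K_i}\{B(z)+\CL(z,0;x,u)\}
\]
tend to $(Y_i,Y_i)$ as $u\to0$. Condition on $B$ and apply Proposition~\ref{p.L}(v). The germ at $u=0$ of $\beta_i(u)-\beta_i(0)$ is then obtained from $\CL_i$ and the germ of $B(Y_i)-B(Y_i+\cdot)$, by the same rule that produces the germ of $W_i$ from $\CL_i$ and $R_i$.

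The $k$ germs of $B$ are independent, because the $K_i$ are disjoint. By Proposition~\ref{p.fp}(iv), their joint law is absolutely continuous with respect to that of the germs of $R_1,\dots,R_k$. The conclusion of Step~1 therefore holds almost surely with $\beta_i-\beta_i(0)$ in place of $W_i$. Since $\Pi\one=0$, this gives $\liminf_nO(0,2^{-n})\le C\eta$, and $\eta$ is arbitrary.
\end{proof}

\section{The upper bounds}\label{s.upper}

For $n\ge1$, define
\[
\CT_n=\{t\in\R:\ k(p,t)-j(p,t)\ge n\text{ for some source }p\}.
\]
By Proposition~\ref{p.geo}(iv), $j(p,t)\le3$ always. We allow $k(p,t)=\infty$ until it has been ruled out.

\begin{prop}\label{p.upper}
Almost surely, $\dim\CT_1\le2/3$, $\dim\CT_2\le1/3$ and $\CT_3=\varnothing$. Moreover, $\dim X_{j,k}\le3-k/3-j(j-1)/6$ whenever $j\le3$ and $j\le k\le j+2$.
\end{prop}

We cover the exceptional triples by countably many sets on which the source and the terminal time separate. On each of these, we show that the relative heights of the peaks may be treated as generic.

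\subsection{Separating the source from the terminal time}

A \emph{chart} of size $k$ consists of:
\begin{itemize}
\item rational times $r_0<r<r'$;
\item labels of $k$ junctions $w_1,\dots,w_k$ at level $r_0$, known at time $r$, with repetitions allowed;
\item disjoint compact intervals $J_1,\dots,J_k$, and a compact interval $K_i$ in the interior of each $J_i$, all of positive length and with rational endpoints.
\end{itemize}
There are countably many charts.

To a chart we attach a random function $g$. Let $f=\CL(w_i;\cdot,r)$ on $J_i$, and $f=-\infty$ outside $\bigcup_i J_i$. Put
\[
\tilde g(z)=\max_v\{f(v)+\CL(v,r;z,r')\}.
\]
Let $N$ be the least integer with $\bigcup_i J_i\subset[-N,N]$. Set $g=\tilde g$ on $[-N,N]$, and $g(\pm(N+z))=\tilde g(\pm N)+B'(\pm z)$ for $z\ge0$. Here $B'$ is a two-sided Brownian motion independent of $\CL$, and the same $B'$ is used for all charts.

The function $f$ is $\CF_r$-measurable. Proposition~\ref{p.fp}(ii) thus shows that
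\begin{equation}\label{e.ac}
\text{given $\CF_r$, the law of $g-g(0)$ is absolutely continuous with respect to Wiener measure on $\R$.}
\end{equation}
Also, $g$ and $\CF_r$ are jointly independent of the landscape after time $r'$.

Fix smooth compactly supported functions $\varphi_i$, depending only on the intervals, with $\varphi_i=1$ on $J_i$ and $\varphi_i=0$ on the other $J_{i'}$. For $a\in\R^k$, write $\varphi_a=\sum_i a_i\varphi_i$. For a source $p$ below level $r_0$, a time $t>r'$ and a continuous function $h$ of at most linear growth, put
\[
\alpha_i(p)=\CL(p;w_i),\qquad
\beta_i(t;h)=\max_{z\in\R,\,x\in K_i}\{h(z)+\CL(z,r';x,t)\}.
\]
Finally, let $S(h)$ be the set of such $(p,t)$ for which
\begin{equation}\label{e.S}
\alpha(p)+\beta(t;h+\varphi_a)-a\in\R\one\qquad\text{for every }a\in[-1,1]^k .
\end{equation}
This set is closed in its domain, and it is unchanged when a constant is added to $h$.

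\begin{lem}\label{l.cover}
Almost surely, the following holds. Let $\gamma_1,\dots,\gamma_k$ be polymers of some $(p,t)\in X$ with distinct endpoints. Then $(p,t)\in S(g)$ for some chart of size $k$ in which $w_i$ and $w_{i'}$ have the same label whenever $\gamma_i$ and $\gamma_{i'}$ share an initial segment.
\end{lem}

\begin{proof}
Write $p=(y,s)$. Choose a rational $r_0\in(s,t)$ so close to $s$ that polymers with a common initial segment still agree at time $r_0$. By Lemma~\ref{l.junction}(b), the points $w_i=(\gamma_i(r_0),r_0)$ are junctions known at some time before $t$. Give equal points the same label. Choose the intervals so that $\gamma_i(t)\in K_i$.

Now let the rationals $r<r'<t$ tend to $t$. By continuity of $\CL$, the function $f$ stays bounded on $\bigcup_i J_i$. By Proposition~\ref{p.L}(ii), there is then a constant $C$, independent of $r$, $r'$ and $a\in[-1,1]^k$, such that $g+\varphi_a\le C+|z|$ on $\R$ and $g+\varphi_a\ge-C$ on $\bigcup_i J_i$. Localization and the continuity of $\gamma_i$ give three facts once $t-r$ is small.
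\begin{itemize}
\item For $z\in J_i$, the maximum defining $\tilde g(z)$ is attained only in $J_i$.
\item For $x\in K_i$, the maximum over $z$ in $\beta_i(t;g+\varphi_a)$ is attained only in $J_i$.
\item The path $\gamma_i$ stays in $J_i$ during $[r,t]$.
\end{itemize}
By the first two, $\alpha_i(p)+\beta_i(t;g+\varphi_a)-a_i$ equals
\[
\max_{v,z\in J_i,\ x\in K_i}\big\{\CL(p;w_i)+\CL(w_i;v,r)+\CL(v,r;z,r')+\CL(z,r';x,t)\big\}.
\]
Each sum here is at most $\Max(p,t)$. By the third fact, this value is attained along $\gamma_i$. It does not depend on $i$, so \eqref{e.S} holds.
\end{proof}

\subsection{Generic heights}

Given a chart, let $\Sigma_j$ be the set of sources $p=(y,s)$ with $s<r_0$ from which there are $j$ geodesics to level $r$ that are pairwise disjoint during $(s,r)$. This set is determined by $\CF_r$. It is $\sigma$-compact, by Proposition~\ref{p.geo}(i) and Lemma~\ref{l.junction}(a). Its points are $j$-stars, so $\dim\Sigma_j\le5/3-j(j-1)/6$.

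\begin{lem}\label{l.generic}
For each chart of size $k$, the following hold almost surely.
\begin{enumerate}[label=\textup{(\alph*)}]
\item For $j\le 3$, the set $\{(p,t)\in S(g):p\in\Sigma_j\}$ has dimension at most $\big(3-k/3-j(j-1)/6\big)_+$.
\item Suppose that the junctions carry at most $k-n$ distinct labels. If $n\in\{1,2\}$, the projection of $S(g)$ to the $t$-axis has dimension at most $1-n/3$. If $n=3$, then $S(g)$ is empty.
\end{enumerate}
\end{lem}

\begin{proof}
Let $B$ be a two-sided Brownian motion independent of $\CL$. For $a\in\R^k$, put
\[
Z_a=\{(p,t):\ \alpha(p)+\beta(t;B)+a\in\R\one\}.
\]

\emph{Step 1: Almost surely, the conclusions hold for $Z_a$, for almost every $a$.} By Proposition~\ref{p.L}(ii), the maximum defining $\beta_i(t;B)$ can be restricted to a compact set, locally uniformly in $t>r'$. By Proposition~\ref{p.L}(iii), both $\alpha$ and $\beta(\cdot\,;B)$ are therefore locally H\"older-$\frac13^-$ for the distance \eqref{e.dist}.

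For (a), the sets $Z_a$ are the fibres of the map $(p,t)\mapsto\alpha(p)+\beta(t;B)$, regarded as taking values in $\R^k/\R\one\cong\R^{k-1}$. Restrict this map to $\Sigma_j\times(r',\infty)$, a set of dimension at most $8/3-j(j-1)/6$. By Lemma~\ref{l.slice}, almost every fibre has dimension at most the positive part of $8/3-j(j-1)/6-(k-1)/3$. This is the stated bound.

For (b), we can choose $n$ linearly independent differences $a_i-a_{i'}$ in which $w_i$ and $w_{i'}$ have the same label. They form a surjective linear map $\Pi:\R^k\to\R^n$ with $\Pi\one=0$ and $\Pi\alpha(p)=0$ for every $p$. Hence
\[
(p,t)\in Z_a\quad\Longrightarrow\quad\Pi\beta(t;B)=-\Pi a .
\]
If $n\le2$, Lemma~\ref{l.slice} shows that for almost every $a$ the solutions $t$ form a set of dimension at most $1-n/3$. If $n=3$, Proposition~\ref{p.null} shows that for almost every $a$ there are no solutions.

\emph{Step 2: Removing the shift.} By Fubini's theorem, there is a deterministic $a\in[-1,1]^k$ for which the conclusions hold almost surely for $Z_a$. Taking $h=B+\varphi_a$ and the shift $-a$ in \eqref{e.S} shows that $S(B+\varphi_a)\subset Z_a$. So they hold almost surely for $S(B+\varphi_a)$.

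The sets $S(h)$ and $\Sigma_j$ are functions of three objects: the landscape up to time $r$, the function $h-h(0)$, and the landscape after time $r'$. By the Cameron--Martin theorem, the law of $B+\varphi_a-\varphi_a(0)$ is equivalent to Wiener measure. By \eqref{e.ac} and the independence noted after it, the joint law of the three objects for $h=g$ is absolutely continuous with respect to their joint law for $h=B+\varphi_a$. The conclusions thus hold almost surely for $S(g)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.upper}]
Work on the event that Lemma~\ref{l.cover} holds and that Lemma~\ref{l.generic} holds for every chart.

Suppose that $j=j(p,t)$ and $k(p,t)\ge j+n$. Choose $j+n$ maximizers and the leftmost geodesic from $p$ to each. If two of these meet at a point other than $p$, they agree up to that point, since each restricts to the leftmost geodesic from $p$ to it. Group together the geodesics that share an initial segment. Representatives of different groups meet only at $p$, so there are at most $j$ groups.

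By Lemma~\ref{l.cover}, $(p,t)\in S(g)$ for a chart of size $j+n$ with at most $j$ distinct labels. Lemma~\ref{l.generic}(b) and the countability of the set of charts give the claims about $\CT_n$.

If $(p,t)\in X_{j,k}$, apply Lemma~\ref{l.cover} to polymers ending at all $k$ maximizers. In the resulting chart $p\in\Sigma_j$, since $(p,t)$ has $j$ polymers that meet only at $p$. Lemma~\ref{l.generic}(a) gives the bound on $\dim X_{j,k}$.
\end{proof}

\section{The lower bounds}\label{s.lower}

We now show that one or two extra maximizers can be added to those of a suitable junction, at every time in an interval.

\begin{prop}\label{p.lower}
Almost surely, there exist a junction $w$ known at a negative time, a number $\eps>0$, and a non-empty open rectangle $U=U_1\times U_2$ of sources at negative levels, such that for every $t\in[0,\eps]$:
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $k(p,t)=k(w,t)$ for every $p\in U$;
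\item for every $s\in U_2$ there is $y$ with $k(y,s,t)\ge k(w,t)+1$;
\item there is a source $p$ with $k(p,t)\ge k(w,t)+2$.
\end{enumerate}
\end{prop}

\subsection{Polymers with a fixed terminal time}

\begin{lem}\label{l.fixed}
Almost surely, the following hold.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Suppose that two polymers with terminal time $0$ pass through a common point at a level $\tau<0$, and that at least one of them starts before $\tau$. Then they agree on $[\tau,0]$.
\item The set $M$ of endpoints of all polymers with terminal time $0$ is countable.
\end{enumerate}
\end{lem}

\begin{proof}
Fix a junction $w$ known at a rational time $r<0$, and a rational $r'\in(r,0)$. At time $r'$, every polymer of $(w,0)$ is at a maximizer of
\[
z\mapsto\CL(w;z,r')+\Max(z,r',0).
\]
The second term is continuous and independent of $\CF_{r'}$. Given $\CF_r$, the first term is a KPZ fixed point started from $\CL(w;\cdot,r)$, so Proposition~\ref{p.fp}(ii) applies to it.

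The sum of a Brownian motion and an independent continuous function almost surely has different maxima on two given disjoint compact intervals. Indeed, the Brownian increment across the gap between them has a density and is independent of everything else involved. Applying this to rational intervals shows that the function above has a unique maximizer. Thus, almost surely, for every such $w$ and $r$, all polymers of $(w,0)$ agree on $[r,0]$.

For (a), let $\gamma$ be the polymer that starts before $\tau$, and let $\gamma'$ be the other. By Lemma~\ref{l.junction}(b), $\gamma$ passes through a junction $w$ known at a rational time $r<\tau$. The part of $\gamma$ after $w$ is a polymer of $(w,0)$. So is the path that follows $\gamma$ from $w$ until time $\tau$ and then follows $\gamma'$. These agree on $[r,0]$, which proves (a).

For (b), every point of $M$ is the unique maximizer of $(w,0)$ for one of countably many junctions $w$.
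\end{proof}

\subsection{Proof of Proposition~\ref{p.lower}}

\emph{Step 1: Three competing regions.} The set of endpoints of polymers from level $-1$ to time $0$ is closed, by Proposition~\ref{p.L}(ii) and continuity. It is also countable, and hence nowhere dense. Choose an interval $K=[c_-,c_+]$ that avoids it, with $c_-<c_+$ and $c_\pm\notin M$.

Let $A_-(p,t)$, $A_0(p,t)$ and $A_+(p,t)$ be the maxima of $\CL(p;\cdot,t)$ over $(-\infty,c_-]$, $K$ and $[c_+,\infty)$. They are continuous in $(p,t)$. By Proposition~\ref{p.L}(iv), $A_0-A_-$ and $A_+-A_0$ are non-decreasing in $y$. By Proposition~\ref{p.L}(ii), $A_-$ is strictly the largest of the three for all sufficiently negative $y$, and $A_+$ is strictly the largest for all sufficiently positive $y$. These thresholds are locally uniform in $(s,t)$. Define
\[
D(s,t)=\max_y\,\min\{A_0-A_-,\,A_0-A_+\}(y,s,t).
\]
There is a $y$ at which $A_-=A_+$, and by monotonicity the maximum is attained at any such $y$. These points are locally bounded, so $D$ is continuous. We record two properties.
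\begin{itemize}
\item $D(s,t)\ge0$ if and only if some source at level $s$ has a maximizer in $K$ at time $t$.
\item If $D(s,t)=0$, then $A_-=A_0=A_+$ at some source at level $s$.
\end{itemize}

\emph{Step 2: A source with three maximizers.} Our choice of $K$ gives $D(-1,0)<0$. For $s$ close to $0$, a source below the midpoint of $K$ has all its maximizers in the interior of $K$, so $D(s,0)>0$. Let $s_*$ be the first zero of $D(\cdot,0)$ after $-1$. There is a source $p_*=(y_*,s_*)$ at which $A_-=A_0=A_+$. Since $c_\pm\notin M$, the triple $(p_*,0)$ has maximizers
\[
x_-<c_-<Y<c_+<x_+ .
\]

By Lemma~\ref{l.fixed}(a), two distinct polymers of $(p_*,0)$ cannot meet at times arbitrarily close to $s_*$, other than $s_*$ itself. Four distinct polymers would thus make $p_*$ a $4$-star. So there are exactly three. In particular, $Y$ is the only maximizer in $K$, and there is a unique geodesic $\gamma$ from $p_*$ to $(Y,0)$.

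Moreover, $p_*$ is the only source at level $s_*$ with a maximizer in $K$ at time $0$. A polymer from a point left of $p_*$ to $K$ would cross the polymer from $p_*$ to $x_-$ at a time in $(s_*,0)$. This contradicts Lemma~\ref{l.fixed}(a), since their endpoints differ. Points right of $p_*$ are excluded in the same way, using $x_+$.

Finally, by Lemma~\ref{l.fixed}(a), each point $(\gamma(s),s)$ with $s_*<s<0$ has $Y$ as its only maximizer at time $0$. Using Lemma~\ref{l.junction}(b), choose one of these points that is a junction known at a negative time, and call it $w$.

\emph{Step 3: The maximizers in $K$ are those of $w$.} We claim that there is $\eps_0>0$, with $s_*+\eps_0$ below the level of $w$, for which the following holds.
\begin{quote}
$(*)$ Suppose that $|s-s_*|\le\eps_0$, that $0\le t\le\eps_0$, and that $(y,s,t)$ has a maximizer in $K$. Then its maximizers in $K$ are exactly the maximizers of $(w,t)$, and they lie in the interior of $K$.
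\end{quote}

Consider any sequences $p_n=(y_n,s_n)$ and $t_n\geq0$ with $s_n\to s_*$ and $t_n\to0$. Let $x_n\in K$ be any maximizer of $(p_n,t_n)$, and let $x_n'$ be any maximizer of $(w,t_n)$. By Proposition~\ref{p.L}(ii), the sequences $y_n$ and $x_n'$ are bounded. Limits of maximizers are maximizers, so Step~2 gives $p_n\to p_*$, $x_n\to Y$ and $x_n'\to Y$.

Geodesics from $p_n$ to $(x_n,t_n)$ and to $(x_n',t_n)$ therefore converge to $\gamma$. By Lemma~\ref{l.junction}(a), both pass through $w$ for large $n$. Hence
\[
\CL(p_n;x_n,t_n)-\CL(p_n;x_n',t_n)=\CL(w;x_n,t_n)-\CL(w;x_n',t_n).
\]
The left side is non-negative and the right side is non-positive, so both vanish. For large $n$, then, $x_n$ is a maximizer of $(w,t_n)$, $x_n'$ is a maximizer of $(p_n,t_n)$, and both are interior to $K$. As the sequences were arbitrary, $(*)$ follows.

\emph{Step 4: Moving the source.} Choose levels $s_-<s_*<s_+$, both within $\eps_0/2$ of $s_*$, with $s_->-1$. Then $D(s_-,0)<0$. At the source $(\gamma(s_+),s_+)$ and time $0$, we have $A_0>\max\{A_-,A_+\}$. By continuity there are $\eps\in(0,\eps_0]$ and an open rectangle $U$ about that source, with levels within $\eps_0$ of $s_*$, such that for all $t\in[0,\eps]$,
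\[
D(s_-,t)<0\qquad\text{and}\qquad A_0>\max\{A_-,A_+\}\text{ on }U .
\]

Fix such a $t$. A source in $U$ has all its maximizers in $K$, so $(*)$ gives (1).

For (2), start from a point of $U$ at level $s$, and increase $y$ until $A_0=A_+$. By monotonicity, $A_0>A_-$ still holds there. This source has $k(w,t)$ maximizers interior to $K$, by $(*)$, and another in $[c_+,\infty)$.

For (3), note that $D(s_-,t)<0<D(s_+,t)$. So $D(s,t)=0$ for some $s\in(s_-,s_+)$, and at some source at that level $A_-=A_0=A_+$. It has $k(w,t)$ maximizers interior to $K$, one more in $(-\infty,c_-]$, and one more in $[c_+,\infty)$. \qed

\section{Proofs of Theorems~\ref{t.main}, \ref{t.Ek} and \ref{t.times}}\label{s.proof}

\emph{Step 1: The possible types.} By definition $j\le k$. We have $j\le3$ by Proposition~\ref{p.geo}(iv), and $k\le j+2$ because $\CT_3$ is empty. Proposition~\ref{p.upper} also gives the upper bounds in Theorem~\ref{t.main}.

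\emph{Step 2: The lower bounds in Theorem~\ref{t.main}.} Let $w'$ be a junction known at a rational time $r$. Given $\CF_r$, the process $\CL(w';\cdot,t)$, $t\ge r$, is a KPZ fixed point whose initial data decay parabolically. Proposition~\ref{p.fp}(iii) thus holds simultaneously for all junctions. In particular it holds for the junction $w$ of Proposition~\ref{p.lower}.

For $m\in\{1,2,3\}$, put
\[
T_m=\{t\in[0,\eps]:k(w,t)=m\}\setminus\CT_m .
\]
The first set has dimension $(4-m)/3$, and $\dim\CT_m\le(3-m)/3$. Hence $\dim T_m=(4-m)/3$. For $t\in T_m$, every source satisfies
\begin{equation}\label{e.excess}
k(p,t)-j(p,t)\le m-1 .
\end{equation}

\emph{Type $(3,m+2)$.} For each $t\in T_m$, part (3) of Proposition~\ref{p.lower} gives a source with $k\ge m+2$. By \eqref{e.excess} and $j\le3$, its type is $(3,m+2)$. Projection to the $t$-axis does not increase dimension, so $\dim X_{3,m+2}\ge(4-m)/3$.

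\emph{Type $(2,m+1)$.} Let $\Lambda$ be the set of $(y,s,t)$ with $s\in U_2$, $t\in T_m$ and $k\ge m+1$. By part (2), its fibre over each $s\in U_2$ projects onto $T_m$. Lemma~\ref{l.slice} gives $\dim\Lambda\ge1+(4-m)/3>1$. By \eqref{e.excess}, each point of $\Lambda$ has type $(2,m+1)$ or has $j=3$. The points with $j=3$ form a set of dimension at most $1$, by Step~1. Hence $\dim X_{2,m+1}\ge(7-m)/3$.

\emph{Type $(1,m)$.} By part (1), $k=m$ throughout $U\times T_m$. By Lemma~\ref{l.slice}, this set has dimension at least $5/3+(4-m)/3=3-m/3$. By Step~1, its points with $j\ge2$ form a set of smaller dimension. Hence $\dim X_{1,m}\ge3-m/3$.

In each case the lower bound equals $3-k/3-j(j-1)/6$. This proves Theorem~\ref{t.main}.

\emph{Step 3: Proof of Theorem~\ref{t.times}.} If some source has at least four maximizers at time $t$, then $t\in\CT_1$. If it has five, then $t\in\CT_2$. This gives the upper bounds. Step~2 produced a source with four maximizers for each $t\in T_2$, and one with five for each $t\in T_3$. This gives the lower bounds.

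\emph{Step 4: Proof of Theorem~\ref{t.Ek}.} By Theorem~\ref{t.main}, the set of triples with at least $k$ maximizers is empty for $k=6$. For $k=2,3,4,5$ it has dimension $d_k=7/3,\,2,\,4/3,\,1/3$ respectively. It contains $E_k$, so only the lower bounds remain.

This set is the union over $n\ge1$ of the sets $E_k^n$ of triples with $|s|,|t|\le n$ and $t-s\ge n^{-3}$ that have $k$ maximizers at pairwise distance at least $n^{-2}$. Fix $d<d_k$. For some $n$, the event $\dim E_k^n>d$ has positive probability. By scale invariance, with positive probability the part of $E_k$ with $s,t\in[-n^4,n^4]$ has dimension greater than $d$. Translates of this event to disjoint time intervals are independent and equally likely. Almost surely one of them occurs, so $\dim E_k>d$. Let $d\uparrow d_k$. \qed

\appendix

\section{Hausdorff dimension of fibres}

Hausdorff dimension is countably stable. Also, $\dim(\Sigma\times\R)\le\dim\Sigma+1$ for a set $\Sigma$ of sources, since a unit time interval is covered by $\lceil1/\delta\rceil$ intervals of length $\delta$. The only other fact we need is the following form of the classical slicing inequality of Eilenberg and Marstrand.

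\begin{lem}\label{l.slice}
Let $\Sigma$ be a subset of $X$ or of a time axis, and let $\Phi:\Sigma\to\R^n$. Suppose that the image of every set $Q\subset\Sigma$ lies in a Borel set $Q'$ of measure at most $C\,\mathrm{diam}(Q)^\theta$. Then, for almost every $a\in\R^n$,
\[
\dim\Phi^{-1}(a)\le(\dim\Sigma-\theta)_+ .
\]
In particular, this conclusion holds with $\theta=n/3$ if $\Phi$ is locally H\"older-$\frac13^-$, with $\theta=1$ for the projection to $s$, and with $\theta=5/3$ for the projection to $(y,s)$.
\end{lem}

\begin{proof}
Let $d>\max\{\dim\Sigma,\theta\}$. For each $N$, cover $\Sigma$ by subsets $Q_{N,i}$ with $\sum_i\mathrm{diam}(Q_{N,i})^d\le2^{-N}$. Put
\[
F_N(a)=\sum_{i:\ a\in Q_{N,i}'}\mathrm{diam}(Q_{N,i})^{d-\theta}.
\]
Then $\int F_N\le C2^{-N}$, so $F_N(a)\to0$ for almost every $a$. The sets counted in $F_N(a)$ cover $\Phi^{-1}(a)$, and their diameters tend to zero as $N\to\infty$. Hence $\dim\Phi^{-1}(a)\le d-\theta$. Now let $d$ decrease along a sequence.

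For a locally H\"older-$\frac13^-$ map, split $\Sigma$ into countably many pieces on which the H\"older bounds are uniform, and let $\theta\uparrow n/3$. The two projections satisfy the hypothesis by \eqref{e.dist}.
\end{proof}

\end{document}
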